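\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\DD{{\mathbb D}}
\def\O{{\mathcal O}}
\def\N{{\mathcal N}}
\def\CC{{\mathcal C}}
\def\T{{\mathcal T}}
\def\m{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Flops of fourfolds with smooth fibers]
{Flops of fourfolds with smooth two-dimensional fibers are derived equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bondal and Orlov conjectured that a flop between smooth varieties induces an equivalence of derived categories. We prove this for flops of smooth projective fourfolds over $\C$ whose two-dimensional fibers are smooth. Nothing is assumed about their normal bundles, the other fibers, or the relative Picard number. The kernel is the graph of the flop, enlarged by some products of surfaces, and the same cycle identifies the integral Chow motives. The main point is a two-sided bound on an intersection number, which forces one of two natural kernels to work.
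\end{abstract}

\maketitle

\section{Introduction}

Birational smooth minimal models have equal Hodge numbers, and this is expected to come from an equivalence of derived categories. We study this expectation in dimension four. By a \textit{flop} we mean a pair of birational morphisms
$$ f: X \longrightarrow S, \qquad g: Y \longrightarrow S $$
from smooth projective fourfolds over $\C$ to a normal Gorenstein projective fourfold, with two properties. Neither morphism contracts a divisor, and there is an $f$-ample divisor $D$ whose strict transform $D_Y$ is such that $-D_Y$ is $g$-ample.

Put $W = X \times_S Y$, let $p: W \to X$ and $q: W \to Y$ be the projections, and let $Z \subset W$ be the closure of the graph of $X \dashrightarrow Y$. A closed subscheme $P \subset W$ defines a functor
$$ \Phi_P = Rq_{*}(\O_P \otimes^L_{\O_X} - ) : D^b(X) \longrightarrow D^b(Y). $$
Fibers are always taken with their scheme structure. Our main result is the following.

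\begin{theorem}\label{Main}
Suppose that every two-dimensional fiber of $f$ and of $g$ is smooth. Then $D^b(X) \cong D^b(Y)$. More precisely, $\Phi_P$ is an equivalence for the reduced union
$$ P = Z \cup \bigcup_{s \in S_1} f^{-1}(s) \times g^{-1}(s), $$
where $S_1$ is a suitable set of points with two-dimensional fiber.
\end{theorem}

\begin{corollary}\label{Motive}
In this situation $[P]$ is an isomorphism between the Chow motives of $X$ and $Y$ with integral coefficients, and its inverse is its transpose. In particular it gives isomorphisms of Hodge structures $H^i(X,\Z) \cong H^i(Y,\Z)$ which respect Poincar\'e duality.
\end{corollary}

The problem is local on $S$. We say that $\Phi_P$ is an \textit{equivalence at $s$} if it becomes one after base change to $\widehat{\O}_{S,s}$. The key step is the next proposition, which also allows singular fibers.

\begin{proposition}\label{Key}
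Let $s \in S$ be a point such that $f^{-1}(s)$ is an integral surface and a local complete intersection. Assume that, over a neighborhood of $s$, the scheme $W$ is reduced and $R^1p_{*}\O_Z = R^1q_{*}\O_Z = 0$. Then at least one of $\Phi_Z$ and $\Phi_W$ is an equivalence at $s$.
\end{proposition}

The condition on $Z$ holds if $Z$ is normal, by the Leray spectral sequence for a resolution. To prove the proposition, we test the two functors on small surfaces transversal to the fiber. An intersection number between their two transforms turns out to lie between $-1$ and $1$. This forces one of the cycles $[Z]$ and $[W]$ to be an isometry, and we then show that no obstruction of lower order remains.

Let us recall what was known. Batyrev \cite{Batyrev} and Wang \cite{Wang} compared the Betti numbers of birational minimal models. The Hodge numbers were compared by Kontsevich's motivic integration and, by an arithmetic method, by Ito \cite{Ito}; see \cite{SS} for integral cohomology. These counting methods produce no map between the cohomology groups. The derived equivalence was conjectured by Bondal and Orlov \cite{BO} and, for $K$-equivalent varieties, by Kawamata \cite{Kawamata}. Bridgeland proved it for threefolds \cite{Bridgeland}. His theorem was extended, always for fibers of dimension at most one, in \cite{Chen}, \cite{VdB} and \cite{BB}.

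Two-dimensional fibers first occur in dimension four. For the Mukai flop, Kawamata and Namikawa showed that $\Phi_W$ is an equivalence although $\Phi_Z$ is not (\cite{Kawamata}, \cite{Namikawa}). Toroidal flops are treated in \cite{Kawamata2}. Toda and Uehara constructed tilting generators for two-dimensional fibers under a vanishing hypothesis \cite{TU}. Recently Rampazzo and Zhang settled, in dimension at most $15$, the $K$-equivalences which are resolved by one smooth blow-up on each side \cite{RZ}. In Theorem \ref{Main}, families of flopping curves of any type may run into the surfaces, so the exceptional locus is in general reducible and singular. Flops of smooth fourfolds are also discussed among the open problems in \cite{Report}.

The paper is organized as follows. In \S\ref{Geometry} we collect geometric facts on flops. In \S\ref{Functors} we introduce a functor which measures the failure of $\Phi_P$ to be an equivalence, and in \S\ref{Criteria} we give two criteria for it to vanish. In \S\ref{Numbers} we bound the intersection number and prove Proposition \ref{Key}. Theorem \ref{Main} and its corollary are proved in \S\ref{Proof}.

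\begin{remark}
We do not prove the full conjecture in dimension four. Reducible and nonreduced two-dimensional fibers of $f$ are not covered, and singular ones are covered only under the hypotheses of Proposition \ref{Key}. Moreover, birational smooth minimal fourfolds need not be connected by elementary flops through smooth varieties \cite{FS}.
\end{remark}

\begin{remark}
Several ingredients are borrowed. The category of acyclic sheaves on curves comes from \cite{Bridgeland} and \cite{BB}. Playing depth against duality is how Iyama and Wemyss treat dimension three \cite{IW}. The blow-up in \S\ref{Proof} follows Reid's analysis of canonical threefolds \cite{Reid}, and the description of a flop over a double point by an involution is Koll\'ar's \cite{Kollar}.
\end{remark}

\section{Geometry of flops}\label{Geometry}

We have $K_X = f^{*}K_S$ and $K_Y = g^{*}K_S$, so $S$ has rational singularities. Both morphisms are isomorphisms exactly over the smooth locus of $S$, whose complement has dimension at most one. All fibers have dimension at most two, and only finitely many have dimension two. Thus $W$, $X \times_S X$ and $Y \times_S Y$ have dimension four.

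\begin{lemma}\label{Pullback}
Let $h: X' \to \Spec B$ be a projective morphism of noetherian schemes with $H^i(\O_{X'}) = 0$ for $i>0$, and let $M$ be a $B$-module. If the fibers have dimension at most two, then $H^i(h^{*}M) = 0$ for $i>0$. If they have dimension at most one and $H^0(\O_{X'}) = B$, then also $H^0(h^{*}M) = M$.
\end{lemma}

\begin{proof}
Every globally generated sheaf has $H^2 = 0$. A presentation of $M$ writes $h^{*}M$ as the quotient of a free sheaf by a globally generated one, which gives the first claim. In the second case, the hypercohomology spectral sequence for $R\Gamma(Lh^{*}M) = M$ has two columns and degenerates.
\end{proof}

We call a closed subscheme $P$ with $Z \subset P \subset W$ \textit{admissible} if
$$ Rp_{*}\O_P = \O_X, \qquad Rq_{*}\O_P = \O_Y. $$
By Lemma \ref{Pullback}, $\O_W$ has no higher direct images. If $W$ is reduced, it is therefore admissible, since $p$ and $q$ have connected fibers and normal targets. Similarly $Z$ is admissible as soon as $R^1p_{*}\O_Z$ and $R^1q_{*}\O_Z$ vanish. This is automatic where the fibers have dimension at most one.

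\begin{lemma}\label{Surfaces}
Suppose that $f^{-1}(s)$ contains exactly one irreducible surface $F$. Then $g^{-1}(s)$ contains exactly one irreducible surface $F'$, and both have positive self-intersection. Some irreducible subvariety of $Z \cap (F \times F')$ dominates both factors. Every fiber of $Z \to Y$ over $F'$ has positive dimension.
\end{lemma}

\begin{proof}
A divisor of discrepancy one over a smooth variety is obtained by blowing up the generic point of a subvariety of codimension two. So the surfaces in either fiber correspond to the divisors of discrepancy one over $S$ with center $s$. The center of such a divisor on $Z$ dominates $F$ and $F'$.

For a semismall morphism from a smooth projective variety of dimension $2d$, the intersection form on the $d$-dimensional components of a fiber is definite of sign $(-1)^d$ \cite{dCM}. This gives the positivity.

Suppose that $Z \to Y$ were finite over $y \in F'$. Then $Y \dashrightarrow X$ would be defined at $y$, and for $b \gg 0$ some section of $\O_Y(bD_Y)$ over a neighborhood of $s$ would not vanish at $y$. But $D_Y$ is negative on a curve in $F'$ through $y$.
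\end{proof}

\begin{lemma}\label{Lines}
Suppose that $F = f^{-1}(s)$ is an integral local complete intersection surface, with normal bundle $\N$. Let $h_0,\dots,h_r$ generate the maximal ideal $\m$ at $s$, or a reduction of it. Then they generate $\N^{\vee}$, so each $x \in F$ gives a line $\ell_x = \PP(\N_x) \subset \PP^r$. These lines sweep out a threefold and have no common point. Two general ones are disjoint.
\end{lemma}

\begin{proof}
The blow-up of $X$ along $F$ maps onto the blow-up of $S$ at $s$. Hence $\PP(\N)$ maps onto the exceptional divisor of the latter, on which the $h_i$ define a finite morphism. So the $h_i$ generate $\N^{\vee}$, and the lines sweep out a threefold. A common point would give a nowhere vanishing section of $\N$, whereas $c_2(\N) = F^2 > 0$. Finally, lines which meet pairwise are concurrent or coplanar.
\end{proof}

\section{Integral functors}\label{Functors}

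In \S\S\ref{Functors}--\ref{Numbers}, $(R,\m)$ is the completed local ring of $S$ at a singular point, not necessarily closed, and $n = \dim R \in \{3,4\}$. We base change everything to $\Spec R$ and keep the notation.

\subsection{The defect}

We fix $P$ with $Z \subset P \subset W$, equal to $Z$ away from the closed fiber. We write $\Phi = \Phi_P$, and $\Psi: D^b(Y) \to D^b(X)$ for the functor with the same kernel. Put $\DD = R\mathcal{H}om(-,\O)$ and $\Phi^{\dagger} = \DD\Psi\DD$.

The dualizing sheaves are trivial, so on $X$ and on $Y$ we have
\begin{equation}\label{Duality}
\RHom_R(\RHom(B,B'),R) \cong \RHom(B',B).
\end{equation}
When the Ext groups have finite length, $\Ext^i(B,B')$ is thus dual to $\Ext^{n-i}(B',B)$. We then write $\chi(B,B')$ for the alternating sum of their lengths.

\begin{lemma}\label{Split}
The functor $\Phi^{\dagger}$ is left and right adjoint to $\Phi$. There are natural decompositions
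$$ \Phi^{\dagger}\Phi B = B \oplus KB, \qquad \Phi\Phi^{\dagger} E = E \oplus K'E. $$
We have $\RHom(KB,B') \cong \RHom(B,KB')$, the same for $K'$, and $\Phi KB \cong K'\Phi B$. If $K=0$, then $\Phi$ is an equivalence. If $P$ is admissible, then $R\Gamma\Phi = R\Gamma$, $R\Gamma\Phi^{\dagger} = R\Gamma$ and $R\Gamma K = R\Gamma K' = 0$.
\end{lemma}

\begin{proof}
Both $\RHom(E,\Phi B)$ and $\RHom(\Phi^{\dagger}E,B)$ compute the cohomology of the derived pullback of $B \boxtimes \DD E$ to $P$. So $\Phi^{\dagger}$ is a left adjoint, and by (\ref{Duality}) a right adjoint.

Consider the composite $B \to \Phi^{\dagger}\Phi B \to B$ of the unit of one adjunction and the counit of the other. For a line bundle $B$ it is an element of $R$. This element is invertible on the regular locus, hence is a unit. Line bundles generate $D^b(X)$, so the composite is always an isomorphism. The same argument applies on $Y$.

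Both $\RHom(KB,B')$ and $\RHom(B,KB')$ are the cone of
$$ \RHom(B,B') \longrightarrow \RHom(\Phi B,\Phi B'). $$
Since $R$ is complete, our categories are Krull--Schmidt. Cancelling $\Phi B$ from the two decompositions of $\Phi\Phi^{\dagger}\Phi B$ gives $\Phi KB \cong K'\Phi B$. Likewise $\Phi^{\dagger}K'E \cong K\Phi^{\dagger}E$. If $K=0$, then $K'E$ is a summand of $\Phi\Phi^{\dagger}K'E = 0$.

Finally, for admissible $P$ we have $\Phi\O_X = \O_Y$ and $\Phi^{\dagger}\O_Y = \O_X$, so that $K\O_X = K'\O_Y = 0$. The last claims follow by adjunction.
\end{proof}

\subsection{Test objects}

We use three kinds of test objects. The first is $A = \O_X(bD)$ for $b \gg 0$. It is globally generated and has no higher cohomology. The complex $N = \Phi A$ is a sheaf, is a quotient of $g^{*}H^0(A)$, and has determinant $\O_Y(bD_Y)$. If $KA = 0$ for all $b \gg 0$, then $K = 0$.

Next, we call a complex \textit{thin} if its support lies in the closed fiber and has dimension at most one. We call it \textit{acyclic} if $R\Gamma$ of it is zero. The thin acyclic sheaves on $X$ form an abelian category $\CC_X$ of finite length, and similarly we have $\CC_Y$. The cohomology sheaves of a thin acyclic complex are acyclic. A nonzero $G \in \CC_X$ is pure of dimension one. Hence it has projective dimension $n-1$, and $\DD G[n-1] \in \CC_X$. By Riemann--Roch on curves, for every $E \in D^b(X)$,
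\begin{equation}\label{RR}
\chi(E,G) = - c_1(E) \cdot G.
\end{equation}
In the same way, $\chi(E,E') = 0$ if $E$ is supported in codimension two and $E'$ is thin. As $A$ is ample and globally generated, $\RHom(A,G)$ is nonzero and concentrated in degree $1$. So for a thin acyclic complex $E$ on $X$,
\begin{equation}\label{Detect}
\mathcal{H}^j(E) = 0 \iff \Ext^{j+1}(A,E) = 0 \iff \Ext^{n-1-j}(E,A) = 0.
\end{equation}

Lastly, suppose that $n=4$ and that the closed fibers contain exactly one surface each, $F \subset X$ and $F' \subset Y$. Choose rational functions $u,v$ on the original variety $X$ which restrict to coordinates at a general point of $F$. For general $x \in F$, the \textit{plane} at $x$ is
$$ \Pi = \Spec \widehat{\O}_{X,x}/(u-u(x),\,v-v(x)). $$
It is a regular closed subscheme of $X$, finite over $R$ and transversal to $F$, and it meets the exceptional locus only at $x$. Here ``general'' refers to a dense open subset of $F$, which may depend on the objects already chosen. We write $\Pi'$ for a second general plane, and $\Sigma$ for a general plane in $Y$.

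By generic flatness, $\Phi\O_{\Pi}$ is the structure sheaf of $P \times_X \Pi$, regarded as a sheaf on $Y$. It is a quotient of $g^{*}\O_{\Pi}$. For $P = Z$, the scheme $Z \times_X \Pi$ is an integral surface birational to $\Pi$. For a complex $E$ supported in the closed fiber, $\chi(E,\O_{\Pi})$ is its multiplicity along $F$, and $E$ is thin if and only if $\RHom(E,\O_{\Pi}) = 0$ for general $\Pi$.

For $B = A$ or $B = \O_{\Pi}$, we put
$$ T_B = \ker\bigl(g^{*}H^0(B) \to \Phi B\bigr). $$

\subsection{Vanishing lemmas}

\begin{lemma}\label{Ext}
Let $M$ be a finite $R$-module and $V = g^{*}M/T$. Let $V'$ be a coherent sheaf with no higher cohomology, and put $M' = H^0(V')$. Then $\Hom(V,V') \subset \Hom_R(M,M')$, and there is an exact sequence
$$ \Hom(T,V') \to \Ext^1(V,V') \to \Ext^1_R(M,M'). $$
If $M = \O_{\Pi}$ and $M' = \O_{\Pi'}$, then $\Hom_R(M,M') = \Ext^1_R(M,M') = 0$.
\end{lemma}

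\begin{proof}
For $i \leq 1$, the group $\Ext^i(g^{*}M,V')$ injects into $\Ext^i(Lg^{*}M,V') = \Ext^i_R(M,M')$. For the last claim, the two supports meet only at $\m$, and $\O_{\Pi'}$ has depth two.
\end{proof}

\begin{lemma}\label{Upper}
Suppose that $P$ is admissible, and that no associated point of $P$ maps into a curve in the closed fiber of $X$. Let $B$ be $A$ or $\O_{\Pi}$, and suppose that $KB$ is thin. Then $KB \in D^{\leq n-3}$. If moreover $T_B$ is globally generated, then $KB \in D^{\leq n-4}$.
\end{lemma}

\begin{proof}
For $G \in \CC_X$, the sheaf $\mathcal{T}or_{n-1}^{\O_X}(\O_P,G)$ embeds locally in a free $\O_P$-module, so it vanishes. Hence
\begin{equation}\label{Amplitude}
\Phi G \in D^{\geq 2-n}.
\end{equation}
Now let $G = \mathcal{H}^j(KB)$ be the top nonzero cohomology sheaf. By adjunction, $\Hom(\Phi B,\Phi G[-j]) \neq 0$. Let $C$ be the fiber of $Lg^{*}H^0(B) \to \Phi B$. Then $C \in D^{\leq 0}$ and $\mathcal{H}^0(C) = T_B$. Since $\Phi G$ is acyclic,
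$$ \Hom(\Phi B,\Phi G[-j]) = \Hom(C,\Phi G[-j-1]). $$
This is zero for $j > n-3$. For $j = n-3$ it is $\Hom(T_B,\mathcal{H}^{2-n}\Phi G)$, and the lowest cohomology sheaf of an acyclic complex has no sections.
\end{proof}

\begin{lemma}\label{Lower}
Suppose that the closed fibers contain exactly one surface each, and that $P$ is admissible. Suppose that $P=Z$, or that $T_A$ and $T_{\O_{\Pi}}$ are globally generated. If $\chi(\Phi\O_{\Pi},\Phi\O_{\Pi'}) = 0$, then $K\O_{\Pi}$ is thin and lies in $D^{\geq 1}$.
\end{lemma}

\begin{proof}
Put $V = \Phi\O_{\Pi}$ and $V' = \Phi\O_{\Pi'}$. The image of a map from some $T_B$ to $V$ or $V'$ is supported in the closed fiber. Such an image is zero: for $P=Z$ there is no such subsheaf, and in general there is no such section. By Lemma \ref{Ext}, $\Ext^i(V,V')$ and $\Ext^i(V',V)$ vanish for $i \leq 1$. By duality only $\Ext^2$ is left, and it vanishes since $\chi = 0$. So $K\O_{\Pi}$, which is supported in the closed fiber, is thin.

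For $i \leq 1$, the group $\Ext^i(N,V)$ injects into $\Ext^i_R(H^0(A),\O_{\Pi})$. Since $\O_{\Pi}$ has depth two, a nonzero class stays nonzero over the punctured spectrum. So the summand $\Ext^i(A,K\O_{\Pi})$ vanishes, and we conclude by (\ref{Detect}).
\end{proof}

\section{Two criteria for equivalence}\label{Criteria}

\subsection{The graph}

First let $n=3$ and $P=Z$. Then $KA$ is thin, and $KA \in D^{\leq 0}$ by Lemma \ref{Upper}. So $\Ext^i(A,KA) = 0$ for $i \geq 2$. This group is dual to $\Ext^{3-i}(A,KA)$, so $KA=0$, and $\Phi_Z$ is an equivalence. It follows by flat base change that, for $n=4$ and any $P$ as in \S\ref{Functors}, the values of $K$ and $K'$ are supported in the closed fiber.

\begin{proposition}\label{Graph}
Let $n=4$, and let $P=Z$ be admissible. Suppose that one of the following holds.
\begin{enumerate}
\item The closed fibers are curves.
\item They contain exactly one surface each, and $K\O_{\Pi} = 0$ and $K'\O_{\Sigma} = 0$ for general planes.
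\end{enumerate}
Then $\Phi_Z$ is an equivalence. In case $(1)$, moreover, $\Ext^1(G,N) = 0$ for all $G \in \CC_Y$.
\end{proposition}

\begin{proof}
In case (1), all conditions below which involve planes are to be omitted. Put $V = \Phi\O_{\Pi}$. Since $K$ and $K'$ are self-adjoint, all their values are thin. By Lemma \ref{Upper} and duality, $KA = G_0[-1]$ with $G_0 \in \CC_X$. We must show that $G_0=0$.

For $G \in \CC_X$ we have $\Phi G \in D^{[-2,0]}$. The lower bound is (\ref{Amplitude}). For the upper bound, the fibers of the support over $Y$ have dimension at most one, and $\mathcal{H}^1(\Phi G)$ is a quotient of $g^{*}H^1(G) = 0$. The same holds for $\Psi$.

\textit{Step 1. If $E$ is a thin acyclic complex on $Y$ with $\RHom(E,V) = 0$, then the same holds for each cohomology sheaf of $E$.}

For $G \in \CC_Y$ we have $\Hom(G,V) = 0$. We also have $\Hom(V,G) = 0$, since $V$ is globally generated, and hence $\Ext^4(G,V) = 0$. If $G$ is the top cohomology sheaf of $E$, placed in degree $0$, then $\Ext^i(G,V)$ injects into $\Ext^i(E,V) = 0$ for $i = 1,2$. As $\chi(G,V) = 0$, the group $\Ext^3(G,V)$ vanishes too. Now truncate and repeat.

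\textit{Step 2. We enlarge $N$.}

The sheaf $N$ is torsion free, so it lies in $A_Y = \O_Y(bD_Y)$. We have $H^0(A_Y/N) = 0$, because $H^0(N) = H^0(A) = H^0(A_Y)$ and $H^1(N) = 0$. Let $\T$ be the class of thin sheaves $E$ on $Y$ such that $H^1(E) = 0$, and $\Ext^1(E,V) = 0$ for general $\Pi$. It is closed under quotients and extensions. Let $J = N'/N$ be the largest subsheaf of $A_Y/N$ in $\T$. Then $J \in \CC_Y$, and
\begin{equation}\label{Saturated}
\Ext^1(E,N') = \Hom(E,A_Y/N') = 0 \qquad \text{for } E \in \T.
\end{equation}

We claim that $\RHom(J,V) = 0$. The groups in degrees $0$, $1$ and $4$ vanish, and so does $\chi(J,V)$. By duality it is enough to show that $\Ext^1(V,J) = 0$. Since $J$ is acyclic, this group is $\Hom(T_{\O_{\Pi}},J)$. We have injections
$$ \Hom(T_{\O_{\Pi}},J) \hookrightarrow \Ext^1(V,A_Y/N) \hookrightarrow \Ext^2(V,N), $$
the first because $A_Y/N$ has no sections, and the second because $V$ is supported in codimension two. The group on the left has finite length. The group on the right is $\Ext^2(\O_{\Pi},A) \cong \O_{\Pi}$, since $K\O_{\Pi} = 0$. This proves the claim. Hence $\Phi^{\dagger}J$ is thin.

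\textit{Step 3. The cone $Q$ of $A \to \Phi^{\dagger}N'$ is concentrated in degree $2$.}

There is a distinguished triangle
\begin{equation}\label{Triangle}
KA \longrightarrow Q \longrightarrow \Phi^{\dagger}J.
\end{equation}
So $Q$ is thin and acyclic. Dualizing the bounds for $\Psi$ gives $\Phi^{\dagger}J \in D^{[0,2]}$, so $Q \in D^{\leq 2}$. By Lemma \ref{Split}, $\Phi Q$ is thin as well. This means that $\RHom(\DD Q,\Psi\O_{\Sigma}) = 0$ for general $\Sigma$. By Step 1, with $X$ and $Y$ exchanged, $\Phi G$ is thin for every cohomology sheaf $G$ of $Q$.

For such a $G$ and general $\Pi$, we have $\RHom(\Phi G,V) = \RHom(G,\O_{\Pi}) = 0$. So $\mathcal{H}^0(\Phi G) \in \T$ by Step 1. Since $N'$ is torsion free, (\ref{Saturated}) gives $\Ext^j(\Phi G,N') = 0$ for $j \leq 1$.

Suppose that the lowest nonzero cohomology sheaf $G$ of $Q$ lies in degree $j \leq 1$. Since $\Ext^{j+1}(G,A) = 0$, the nonzero map $G[-j] \to Q$ lifts to $\Phi^{\dagger}N'$. This contradicts the vanishing just proved. Hence $Q = G_1[-2]$ with $G_1 \in \CC_X$.

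\textit{Step 4. We count degrees.}

Apply $\chi(A,-)$ to (\ref{Triangle}) and use (\ref{RR}). After dividing by $b$, we obtain
$$ - D \cdot G_1 = D \cdot G_0 + (-D_Y) \cdot J. $$
Since $D$ and $-D_Y$ are ample, $G_0 = 0$ and $J = 0$. In case (1) we have $\CC_Y \subset \T$, so the last claim is (\ref{Saturated}).
\end{proof}

\subsection{Fibers of dimension one}

The next statement is close to results of \cite{Bridgeland}, \cite{Chen}, \cite{VdB} and \cite{BB}. We include a proof because their hypotheses differ slightly from ours.

\begin{corollary}\label{Curves}
If the closed fibers are curves, then $\Phi_Z$ is an equivalence, and $W = Z$ as schemes.
\end{corollary}

\begin{proof}
We already know that $\Phi = \Phi_Z$ is an equivalence. We claim that $\Phi^{-1}\CC_Y \subset D^{[0,1]}$. Dualizing the bounds for $\Psi$ gives $D^{[0,n-2]}$. For $n=4$, the cohomology in degree $2$ vanishes by (\ref{Detect}) and the last claim of Proposition \ref{Graph}. By symmetry and duality, $\Phi\CC_X \subset D^{[-1,0]}$.

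Let $G \in \CC_Y$, and let $E^0, E^1$ be the cohomology sheaves of $\Phi^{-1}G$. By these bounds, the triangle $\Phi E^0 \to G \to \Phi E^1[-1]$ is a short exact sequence in $\CC_Y$. So if $G$ is simple, one of $E^0$ and $E^1$ vanishes. It must be $E^0$, because
$$ \chi(A,\Phi^{-1}G) = \chi(N,G) = -bD_Y \cdot G > 0. $$
Thus $\Ext^1(N,G) = 0$ for all $G \in \CC_Y$.

By induction on $n$, the sheaf $T_A$ is supported in the closed fiber, and it is acyclic by Lemma \ref{Pullback}. So $0 \to T_A \to g^{*}H^0(A) \to N \to 0$ splits. Then $T_A$ is globally generated, hence zero. For $b \gg 0$, it is the direct image of the ideal of $Z$ in $W$ twisted by $A$. So $W=Z$.
\end{proof}

\subsection{The fiber product}

\begin{proposition}\label{Product}
Suppose that the closed fibers contain exactly one surface each. Let $P$ be admissible, and assume the following.
\begin{enumerate}
\item The ideal of $P$ in $W$ is globally generated.
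\item No associated point of $P$ maps into a curve in the closed fiber of $X$.
\item $\chi(\Phi\O_{\Pi},\Phi\O_{\Pi'}) = 0$.
\end{enumerate}
Then $\Phi_P$ is an equivalence.
\end{proposition}

\begin{proof}
By (1), the sheaves $T_A$ and $T_{\O_{\Pi}}$ are globally generated. By Lemmas \ref{Lower} and \ref{Upper}, $K\O_{\Pi}$ lies in both $D^{\geq 1}$ and $D^{\leq 0}$, so it vanishes. Hence $KA$ is thin, and $KA \in D^{\leq 0}$ by Lemma \ref{Upper}. So $\Ext^i(A,KA) = 0$ for $i \geq 2$, and then for all $i$ by duality. By (\ref{Detect}), $KA = 0$.
\end{proof}

\section{Intersection numbers}\label{Numbers}

In this section the closed fibers contain exactly one surface each. We put $e = F^2 = \chi(\O_F,\O_F) > 0$ and
$$ c_P = \chi(\O_{F'},\Phi_P\O_{\Pi}), \qquad a_P = \chi(\Phi_P\O_{\Pi},\Phi_P\O_{\Pi'}). $$

\begin{lemma}\label{Identity}
We have $F'^2 = e$ and $e\,a_P = c_P^2 - 1$. The multiplicity of $\Phi\O_F$ along $F'$ is $c_P$. The numbers $a_P$ and $c_P$ do not change when $X$ and $Y$ are exchanged.
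\end{lemma}

\begin{proof}
The number $c = c_P$ is the multiplicity of $\Phi^{\dagger}\O_{F'}$, and $a = a_P$ is that of $K\O_{\Pi}$. Let $c'$ and $a'$ be the multiplicities of $\Phi\O_F$ and $K'\O_{\Sigma}$. These are the corresponding numbers for $\Psi$, because $\DD$ preserves multiplicities in codimension two. Put $e' = F'^2$.

Computing $\chi(\Phi\O_F,\Phi\O_{\Pi})$ directly and by Lemma \ref{Split} gives $cc' = 1 + ae$. By symmetry, $cc' = 1 + a'e'$. The equality $\chi(\Phi\O_F,\O_{F'}) = \chi(\O_F,\Phi^{\dagger}\O_{F'})$ gives $c'e' = ce$. Since $cc'$ is prime to $ee'$, the numbers $e$ and $e'$ divide each other. So $e=e'$, $c=c'$ and $a=a'$.
\end{proof}

The following inequality is the heart of the paper.

\begin{lemma}\label{Bound}
Under the hypotheses of Proposition \ref{Key}, we have
$$ -1 \leq a_Z + c_Z \leq 1. $$
\end{lemma}

\begin{proof}
Both $Z$ and $W$ are admissible. Put $V = \Phi_Z\O_{\Pi}$ and $U = \Phi_W\O_{\Pi'} = g^{*}\O_{\Pi'}$. The planes embed in $\Spec R$, since $F$ is reduced. So $V$ is the structure sheaf of the strict transform $\widetilde{\Pi} \subset Y$. Since $W$ is reduced, $U$ is the structure sheaf of the reduced union of $\widetilde{\Pi}'$, $F'$ and possibly some curves. Hence $\chi(V,U) = a_Z + c_Z$.

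\textit{The upper bound.} By Lemma \ref{Ext} and duality, $\Ext^i(V,U) = 0$ for $i = 0,4$. It remains to show that $\Ext^2(V,U)$ has length at most one.

The surface $\widetilde{\Pi}$ is Cohen--Macaulay. Indeed, its $S_2$-hull has no global functions besides $\O_{\Pi}$, and $H^1(V) = 0$; so the quotient of the hull by $V$, which has finite length, is zero. Thus $\DD V = \omega[-2]$ for a sheaf $\omega$ on $\widetilde{\Pi}$, and $R\Gamma(\omega) \cong \O_{\Pi}$ by duality. We have
$$ \Ext^2(V,U) = H^0(\omega \otimes^L g^{*}\O_{\Pi'}). $$
The cone of $Lg^{*}\O_{\Pi'} \to g^{*}\O_{\Pi'}$ lies in $D^{\leq -2}$, and the fibers of $\widetilde{\Pi}$ over $R$ have dimension at most one. So this group is a quotient of
$$ H^0(\omega \otimes^L Lg^{*}\O_{\Pi'}) = \O_{\Pi} \otimes_R \O_{\Pi'}. $$
By Lemma \ref{Lines}, the tangent planes of $\Pi$ and $\Pi'$ in $\Spec R$ meet only at the origin. So the last module has length one.

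\textit{The lower bound.} Let $U^{\flat}$ be the structure sheaf of the reduced union $\widetilde{\Pi}' \cup F'$. It is the quotient of $U$ by a thin sheaf, so $\chi(V,U^{\flat}) = \chi(V,U)$. Let $I$ and $I'$ be the ideals of $F' \cap \widetilde{\Pi}$ and $F' \cap \widetilde{\Pi}'$ in $\O_{F'}$. By Lemma \ref{Surfaces} they are proper ideals, so they have no sections. It follows that $R\Gamma(U^{\flat}) = \O_{\Pi'}$.

By Lemma \ref{Ext}, $\Ext^1(U^{\flat},V) = 0$, and hence $\Ext^3(V,U^{\flat}) = 0$. By the same lemma, $\Ext^1(V,U^{\flat})$ is a quotient of
$$ \Hom\bigl(\ker(g^{*}\O_{\Pi} \to V),\,U^{\flat}\bigr) = \Hom(I,I'). $$
The sheaves $I$ and $I'$ are torsion free of rank one on $F'$, and they have the same Hilbert polynomial by generic flatness. So every nonzero map between them is an isomorphism, and $\dim \Hom(I,I') \leq 1$.
\end{proof}

\begin{lemma}\label{Negative}
Under the hypotheses of Proposition \ref{Key}, we have $c_Z \leq 0$.
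\end{lemma}

\begin{proof}
By Lemma \ref{Identity}, $c_Z = \chi(\O_F,\Psi_Z\O_{\Sigma})$. Since $W$ is reduced, $g^{-1}(s)$ is generically reduced along $F'$. So $\m\O_{\Sigma}$ is the maximal ideal. Take a resolution $\Sigma'$ of $Z \times_Y \Sigma$ on which $\m$ generates the ideal of a divisor $E$. Then $E^2 = -1$.

The derived pullback of $\O_F$ to $\Sigma'$ has two cohomology sheaves. They are $\O_E$ in degree $0$ and the line bundle $\ker(\N^{\vee}|_E \to \O_E(-E))$ in degree $-1$. Therefore
$$ c_Z = 1 - c_1(\N^{\vee}) \cdot E. $$
The bundle $\N^{\vee}$ is globally generated, so $c_1(\N^{\vee})$ is nef and $c_1(\N^{\vee})^2 \geq c_2(\N^{\vee}) > 0$. By Lemma \ref{Surfaces}, the image of $E$ is a connected curve through a general point of $F$. Hence $c_1(\N^{\vee}) \cdot E \geq 1$.
\end{proof}

\begin{lemma}\label{Sign}
If $Z$ is admissible and $c_Z = -1$, then $\Phi_Z$ is an equivalence.
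\end{lemma}

\begin{proof}
We have $a_Z = 0$. By Lemmas \ref{Lower} and \ref{Upper}, $K\O_{\Pi} = G[-1]$ with $G \in \CC_X$. The same holds for $\Psi$ and $\Sigma$. Now $\Phi\Phi^{\dagger} = \DD\Psi^{\dagger}\Psi\DD$ and $\DD\O_{\Sigma} = \O_{\Sigma}[-2]$. So $G' = K'\O_{\Sigma}$ is an object of $\CC_Y$, placed in degree $0$.

Put $V = \Phi\O_{\Pi}$. Since $\chi(KA,K\O_{\Pi}) = 0$, Lemma \ref{Split} gives
$$ bD \cdot G = \chi(A,K\O_{\Pi}) = \chi(N,\Phi K\O_{\Pi}) = \chi(N,K'V) = \chi(K'N,V). $$
The last number is $c_Z r$, where $r$ is the multiplicity of $K'N$ along $F'$. We have
$$ r = \chi(K'N,\O_{\Sigma}) = \chi(N,G') = -bD_Y \cdot G'. $$
Therefore $D \cdot G + (-D_Y) \cdot G' = 0$. So $G = 0$ and $G' = 0$, and Proposition \ref{Graph} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Key}]
Put $c = c_Z$, so that $c_W = c+e$. By Lemma \ref{Identity},
$$ e(a_Z + c) = c(c+e) - 1. $$
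Lemma \ref{Bound} leaves three cases.
\begin{itemize}
\item If $a_Z + c = 0$, then $c(c+e) = 1$, which is impossible since $e>0$.
\item If $a_Z + c = -1$, then $(c+1)(c+e-1) = 0$.
\item If $a_Z + c = 1$, then $(c-1)(c+e+1) = 0$.
\end{itemize}
By Lemma \ref{Negative}, we conclude that $c_Z = -1$ or $c_W = \pm 1$. In the first case, $\Phi_Z$ is an equivalence by Lemma \ref{Sign}. In the second case, $a_W = 0$. The scheme $W$ is reduced, and it equals $Z$ away from the closed fiber by Corollary \ref{Curves}. Its other components are products of $F$ with components of $g^{-1}(s)$. So $\Phi_W$ is an equivalence by Proposition \ref{Product}.
\end{proof}

\begin{remark}
For the Mukai flop we have $e=3$, $c_Z = -2$ and $a_Z = 1$. The lower bound of Lemma \ref{Bound} is attained, and $c_W = 1$. This agrees with \cite{Kawamata} and \cite{Namikawa}.
\end{remark}

\section{Proof of the main theorem}\label{Proof}

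Let $s$ be a point such that $F = f^{-1}(s)$ and $F' = g^{-1}(s)$ are smooth surfaces. Let $\widetilde{X}$, $\widetilde{Y}$ and $\widetilde{S}$ be the blow-ups of $X$, $Y$ and $S$ along $F$, $F'$ and $s$. Let $E = \PP(\N)$ be the exceptional divisor of $\widetilde{X}$, and put $H = -E|_E$. Then $K_E = -2H$, the divisor $H$ is base point free, and $d = H^3$ is the multiplicity of $S$ at $s$. We have $d \geq 2$, and we treat $d \geq 3$ and $d=2$ separately.

\subsection{Multiplicity at least three}

\begin{proposition}\label{Three}
If $d \geq 3$, then near $s$ the scheme $W$ is reduced and $Z$ is admissible. Hence $\Phi_Z$ or $\Phi_W$ is an equivalence at $s$.
\end{proposition}

\begin{proof}
We work over a small affine neighborhood of $s$. First we show that $\widetilde{S}$ is normal. By Kawamata--Viehweg vanishing, the ideals $\m_k = H^0(\widetilde{X},\O(-kE))$ satisfy $\m_k/\m_{k+1} = H^0(E,kH)$. Two general members of $|H|$ cut out an elliptic curve of degree $d$. By the same vanishing theorem, its section ring is the quotient of $\bigoplus_k H^0(E,kH)$ by the two sections. Since $d \geq 3$, both rings are generated in degree one. Hence $\m_k = \m^k + \m_{k+1}$ for all $k$. As $\m_j \subset \m^k$ for $j \gg 0$, we get $\m_k = \m^k$. So $\widetilde{S}$ is normal.

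The morphisms $\widetilde{X} \to \widetilde{S} \leftarrow \widetilde{Y}$ are crepant and contract no divisor. They form a flop with respect to the pullback of $D$, because the exceptional divisors are pulled back from $\widetilde{S}$. Their fibers have dimension at most one, since the lines of Lemma \ref{Lines} have no common point. By Corollary \ref{Curves}, the scheme
$$ \Theta = \widetilde{X} \times_{\widetilde{S}} \widetilde{Y} $$
is integral, and it is admissible for this flop.

Let $\pi: \widetilde{X} \times Y \to X \times Y$ be the blow-down, and put $\widetilde{W} = \pi^{-1}(W) = \widetilde{X} \times_S Y$. By Lemma \ref{Pullback}, $R\pi_{*}\O_{\widetilde{W}} = \O_W$. Let $h_0,\dots,h_r$ generate $\m$. Locally on $\widetilde{X}$, write $h_i = t\,t_i$, where $t$ is an equation of $E$. The ideal of $F'$ is locally generated by a regular sequence. So $\widetilde{Y} \subset Y \times \PP^r$ is cut out by the linear forms coming from the relations $\sum \lambda_i h_i = 0$ on $Y$. Hence the ideal $J$ of $\Theta$ in $\widetilde{W}$ is generated by the elements $\sum \lambda_i t_i$.

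In particular $tJ = 0$. If $tz \in J$, then $z \in J$ because $\Theta$ is integral, and so $tz = 0$. Thus $J \cap (t) = 0$, and $\O_{\widetilde{W}}$ embeds in $\O_{\Theta} \times \O_{E \times F'}$. So $\widetilde{W}$ is reduced, and therefore $W$ is reduced.

Locally on $X \times Y$, the sheaf $J$ is a quotient of a sum of copies of $\O(E \times Y)$, so $R^1\pi_{*}J = 0$. Hence $\O_W \to \pi_{*}\O_{\Theta}$ is surjective, and $R\pi_{*}\O_{\Theta} = \O_Z$. Pushing $\O_{\Theta}$ forward through $\widetilde{X}$ and through $\widetilde{Y}$, we see that $Z$ is admissible. Now apply Proposition \ref{Key}.
\end{proof}

\subsection{Multiplicity two}

\begin{proposition}\label{Two}
If $d=2$, then $\Phi_P$ is an equivalence at $s$ for the reduced union $P = Z \cup (F \times F')$.
\end{proposition}

\begin{proof}
We base change to $R = \widehat{\O}_{S,s}$. This ring is Cohen--Macaulay of multiplicity two, so
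$$ R = R_0[z]/(z^2 - \varphi), \qquad R_0 = \C[[x_1,\dots,x_4]], $$
and the $x_i$ generate a reduction of $\m$. The involution $z \mapsto -z$ acts by $-1$ on the class group of $R$. Since $X$ and $Y$ are the ample models of $D$ and $-D$, it lifts to an isomorphism $j: X \to Y$ over $R_0$. Let $\Gamma$ be the graph of $j$.

The scheme $U = X \times_{R_0} Y$ has dimension four. Since $X$, $Y$ and $R_0$ are regular, this fiber product is Tor-independent, and $U$ is a local complete intersection with trivial dualizing sheaf. Its components are $Z$, $\Gamma$ and $F \times F'$.

Clearly $U$ is generically reduced along $Z$ and $\Gamma$. It is so along $F \times F'$ if, in the notation of Lemma \ref{Lines}, a general line $\ell_x \subset \PP^3$ of $F$ is disjoint from a general line of $F'$. Three general lines $\ell_x$ are pairwise disjoint, and the lines which meet all three lie on a quadric. But the lines of $F'$ sweep out $\PP^3$. So $U$ is reduced.

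The ideal of $P$ in $U$ is therefore $\mathcal{H}om(\O_{\Gamma},\O_U) \cong \omega_{\Gamma}$, and we have an exact sequence
$$ 0 \longrightarrow \O_{\Gamma} \longrightarrow \O_U \longrightarrow \O_P \longrightarrow 0. $$
It shows that the ideal of $P$ in $W \subset U$ is globally generated. Together with Lemma \ref{Pullback}, it also shows that $\O_P$ has no higher direct images. As $P$ is reduced with connected fibers, it is admissible.

Finally, $R\Gamma(\O_F) = \C$ by Lemma \ref{Pullback}. So the functor with kernel $\O_U$ sends $\O_F$ to the Koszul complex of $x_1,\dots,x_4$ on $Y$, whose multiplicity along $F'$ is zero. The functor with kernel $\O_{\Gamma}$ sends $\O_F$ to $\O_{F'}$. By Lemma \ref{Identity}, $c_P = -1$ and $a_P = 0$. Proposition \ref{Product} now applies.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $S_1$ be the set of closed points at which $\Phi_Z$ is not an equivalence. By Corollary \ref{Curves}, these points have two-dimensional fibers. Define $P$ as in the theorem. By Propositions \ref{Three} and \ref{Two}, $\Phi_P$ is an equivalence at every closed point of $S$. Hence the natural map
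$$ Rf_{*}R\mathcal{H}om(B,B') \longrightarrow Rg_{*}R\mathcal{H}om(\Phi_PB,\Phi_PB') $$
is an isomorphism for all $B,B' \in D^b(X)$, and $\Phi_P$ is fully faithful. It commutes with the Serre functors, because both canonical bundles come from $S$. So it is an equivalence \cite[Proposition 7.6]{Huybrechts}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Motive}]
The kernel of the inverse of $\Phi_P$ is $\DD\O_P[4]$ twisted by a line bundle, and its four-dimensional cycle is the transpose ${}^t[P]$. The convolution of the two kernels is $\O_{\Delta_X}$. We apply Riemann--Roch with supports in $X \times_S X$ \cite[Chapter 18]{Fulton} and take the terms of dimension four. This gives
$$ {}^t[P] \circ [P] = [\Delta_X] \quad \text{in } \mathrm{CH}_4(X \times_S X) \otimes {\mathbb Q}. $$
The group $\mathrm{CH}_4(X \times_S X)$ is free, since $X \times_S X$ has dimension four. So the equality holds integrally. The same argument gives $[P] \circ {}^t[P] = [\Delta_Y]$.
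\end{proof}

\end{document}
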